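\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\EE}{\bar{\mathbb{Q}}_\ell}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\cs}[1]{\mathcal{#1}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\oK}{{}^{\circ}\!K}
\newcommand{\orho}{{}^{\circ}\!\rho}
\newcommand{\un}{\mathrm{un}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\FT}{FT}
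\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[Perverse geometric types]{Perverse geometric types for tame supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift Yu's construction of supercuspidal types to a fully faithful functor on conjugation-equivariant $\ell$-adic sheaves which preserves perversity, simplicity and purity.
It is defined for every Yu datum, so both hypotheses in the geometrization theorem of Cunningham and Roe can be dropped.
The functor keeps these properties after averaging to the stabilizer of a point in the building, which gives an equivalence of Bezrukavnikov--Chan type for tamely ramified twisted Levi subgroups.
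When the depth-zero reductive quotient is connected, we show that a type is afforded by a simple isotypic perverse sheaf if and only if its depth-zero part is uniform.
This always holds for inner forms of $\GL_n$, and it can fail for $\SL_2$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Yu's construction \cite{Yu01} starts from twisted Levi subgroups $G^0\subset\dots\subset G^d=G$ over a local field $F$, a point $x$ in the building of $G^0$, characters $\phi_i$ of $G^i(F)$, and a cuspidal representation $\varrho$ of $M(k)$.
Here $k$ is the residue field and $M$ is the possibly disconnected reductive quotient of the stabilizer of $x$ in $G^0$.
The construction produces representations $\orho_i$ of compact groups $\oK^i$, the last of which is a type for a supercuspidal representation.
These groups have smooth integral models \cite{Yu15}, so one can ask for sheaves that afford the characters of the types.
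Cunningham and Roe \cite[Theorem 5.2]{CR} found formal $\bar{\mathbb Q}$-linear combinations $\cs{F}_i$ of conjugation-equivariant complexes whose Frobenius traces satisfy
\begin{equation}\label{eq:intro}
t_{\cs{F}_i}=\Tr(\orho_i).
\end{equation}
They take $F$ of characteristic zero and impose two hypotheses.
Their H0 asks that $\pi_0(M)$ be cyclic.
Their H1 asks that the Greenberg transform carrying $\phi_i$ be reductive with cyclic component group, or else that $\phi_i$ be trivial on the rational points of its derived group.

One would like \eqref{eq:intro} to hold with no hypothesis and with $\cs{F}_i$ a simple perverse sheaf.
In this paper we remove the hypotheses, and we show that simplicity can be achieved for some types but not for all.

Let $F$ be any non-archimedean local field of odd residual characteristic, as in Yu's construction.
Let $\bK^i\subset \bG^i_x$ be the algebraic groups over $k$ that model $\oK^i\subset G^i(F)_x$ at a large finite level, and write $\D(H)$ for the conjugation-equivariant derived category of a group $H$.
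For every Yu datum we construct functors
\[
\D(M)\xrightarrow{\ \Y_i\ }\D(\bK^i)\xrightarrow{\ \Av\ }\D(\bG^i_x).
\]
Theorem~\ref{thm:main} says that $\Y_i$ and $\Av\circ\Y_i$ are fully faithful and preserve perversity, simplicity and weights.
The image of $\Y_i$ consists of the \emph{isotypic} objects, those which transform under Yu's group $K^i_+$ as the type does.
On Frobenius traces, $\Y_i$ performs Yu's construction over all unramified extensions of $F$ at once.
In particular, \eqref{eq:intro} always holds with $\cs{F}_i$ a semisimple perverse Weil sheaf, and likewise for the induced type on $G^i(F)_x$.

Now suppose $M$ is connected.
Theorem~\ref{thm:simple} says that $\cs{F}_i$ can be chosen simple and isotypic if and only if $\varrho$ is \emph{uniform}, that is, its character is a linear combination of Deligne--Lusztig characters.
If $\varrho$ lies in the Lusztig series of $s$, this happens exactly when the centralizer of $s$ has only factors of type $A$ and has no rational point outside its identity component.
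Thus every Yu type for an inner form of $\GL_n$ is the trace of a simple pure perverse sheaf.
On the other hand, some types for $\SL_2$ are not the trace of any simple equivariant perverse sheaf, isotypic or not (Example~\ref{ex:SL2}).
We do not know whether ``isotypic'' can be omitted from the criterion in general.
For disconnected $M$ we reduce the question of simplicity to $M$, but we give no explicit criterion.

The closest earlier results concern groups and Levi sequences that split over an unramified extension.
Bezrukavnikov and Chan \cite{BC} proved that parabolic induction is a $t$-exact equivalence between generic categories of sheaves on parahoric subgroups, and iterated it to obtain simple perverse sheaves.
Ivanov, Nie and Z.~Yu \cite{INY} gave a construction in terms of Yu's subgroups.
For large residue fields, these papers and \cite{ZYu} compare the traces of sheaves induced from tori with deep level Deligne--Lusztig characters, and \cite{ZYu} expresses the traces of the simple summands through depth zero.
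All of these constructions use parabolic subgroups over the maximal unramified extension, which are not available for a ramified twisted Levi subgroup.
Our Theorem~\ref{thm:step} gives an equivalence of the same shape as that of \cite{BC} for every tame twisted Levi subgroup and for the full, disconnected, stabilizers.
Our trace formulas hold over every residue field of odd characteristic.
We do not compare our functor with parabolic induction when both exist.

As in \cite{CR}, we use the geometric Weil representation of Gurevich and Hadani \cite{GH}.
The homomorphism along which it is pulled back is usually not surjective, so neither perversity nor simplicity of the pullback is formal.

\bigskip

The paper is organized as follows.
Section~\ref{sec:defs} fixes conventions.
In Section~\ref{sec:jacobi} we show that twisting by the Heisenberg--Weil sheaf is an equivalence, and in Section~\ref{sec:av} we do the same for averaging over a closed orbit.
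Section~\ref{sec:finite} determines the cuspidal characters of connected reductive groups over $k$ that come from simple perverse sheaves.
In Section~\ref{sec:types} we geometrize the characters $\phi_i$, review Yu's construction, and prove the main theorems.

\section{Recollections and definitions}\label{sec:defs}

Let $k$ be a field with $q$ elements and odd characteristic $p$, let $k_n$ be its extension of degree $n$, and write $\sigma$ for Frobenius.
Fix $\ell\neq p$, an isomorphism $\EE\cong\mathbb{C}$, and a nontrivial character $\psi$ of $k$, with Artin--Schreier sheaf $\cs{L}_\psi$.
Varieties and algebraic groups are taken up to perfection, which does not affect \'etale sheaves, and we describe them by their $\bar k$-points.

For an affine algebraic group $H$ over $k$, let $\D(H)$ be the bounded constructible derived category of the conjugation quotient stack $[H/H]$ over $\bar k$.
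A \emph{Weil object} is an object $A$ with an isomorphism $\sigma^*A\to A$.
Its trace function on $H(k_n)$ is $t_{A,n}$, and $t_A=t_{A,1}$.
On a smooth variety we shift the perverse $t$-structure so that local systems in degree zero are perverse.
``Simple'' and ``semisimple'' always refer to $\bar k$.

\begin{definition}
A \emph{perverse embedding} is a fully faithful $t$-exact functor, commuting with $\sigma^*$, which takes simple perverse sheaves to simple perverse sheaves and pure Weil objects to pure Weil objects of the same weight.
\end{definition}

We use the following standard facts \cite{BBD,KW,Lau}.
\begin{itemize}
\item[\textbf{S1}] Let $U$ be connected unipotent. Pullback along a $U$-torsor is a perverse embedding, and so is $\D(H/U)\to\D(H)$ if $U$ is normal in $H$. Forgetting equivariance from $U\rtimes P$ to $P$ is fully faithful.
\item[\textbf{S2}] The Fourier--Deligne transform $\FT$ on a vector bundle of rank $e$ is a $t$-exact equivalence which raises weights by $e$.
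\item[\textbf{S3}] Simple perverse Weil sheaves on a variety with the same trace functions over all $k_n$ are isomorphic.
\end{itemize}
The functors in S1 and S2 also reflect perversity, simplicity and purity.

As in \cite{CR}, a \emph{linear character sheaf} is a multiplicative Weil local system of rank one.
It is conjugation-equivariant \cite[\S4.1]{CR}.
On a group of finite type it has weight zero, since its trace functions are characters of finite groups.
On a commutative group it is called \emph{commutative} if its multiplicative structure is symmetric.
By \cite[Theorem 2.5]{CR}:
\begin{itemize}
\item[\textbf{S4}] If $H$ is a smooth commutative group scheme over $k$, then $\cs{L}\mapsto t_{\cs{L}}$ identifies isomorphism classes of commutative character sheaves with characters of $H(k)$.
\end{itemize}

\begin{lemma}\label{lem:inj}
A linear character sheaf $\cs{L}$ on a connected unipotent group $U$ is determined by $t_{\cs{L}}$.
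\end{lemma}
\begin{proof}
Suppose $t_{\cs{L}}=1$ and $U\neq1$.
Let $U'$ be a nontrivial connected central $k$-subgroup.
Character sheaves on $U'$ are commutative \cite[Lemma 2.4]{CR}, so $\cs{L}|_{U'}$ is trivial by S4, and $\cs{L}$ descends to $U/U'$.
The descended sheaf has trace $1$ by Lang's theorem, and we conclude by induction.
\end{proof}

Let a connected unipotent group $N$ act on a variety by $a:X\times N\to X$, and let $\cs{N}$ be a linear character sheaf on $N$.
A complex $A$ is \emph{$(N,\cs{N})$-isotypic} if $a^*A\cong A\boxtimes\cs{N}$.
For equivariant complexes this is a condition on the underlying complex.
It says that $a^*A\otimes\cs{N}^{-1}$ is a pullback from $X$.
By S1, isotypic objects therefore form a full triangulated subcategory, stable under perverse truncation and perverse subquotients.
Unless we say otherwise, a subgroup $N\subset H$ acts by right translation.
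If $\lambda:N\to\Ga$ is a homomorphism, we write $\D(H)^{N,\lambda}$ for the category of $(N,\lambda^*\cs{L}_\psi)$-isotypic objects.

\section{Sheaves on Jacobi groups}\label{sec:jacobi}

\subsection{The Heisenberg--Weil sheaf}

Let $(V,\omega)$ be a symplectic space over $k$ of dimension $2e$.
Let $V^\sharp=V\times\Ga$ be the Heisenberg group, with product $(v,z)(v',z')=(v+v',z+z'+\frac12\omega(v,v'))$.
Let $W_n$ be the Heisenberg--Weil representation of $(V^\sharp\rtimes\Sp(V))(k_n)$ with central character $\psi_n=\psi\circ\Tr_{k_n/k}$, with the usual normalization in the case of $\SL_2(\mathbb{F}_3)$.
Let $\Omega\subset\Sp(V)$ be the open set where $g-1$ is invertible.
For $g\in\Omega(k_n)$ the character formula of \cite[\S2.2]{GH} reads
\begin{equation}\label{eq:GH}
\Tr W_n((v,z)g)=\epsilon_n(g)\,\psi_n(z+Q_g(v)),\qquad Q_g(v)=\tfrac14\,\omega\Bigl(\frac{g+1}{g-1}v,v\Bigr),
\end{equation}
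where $\epsilon_n(g)$ is the quadratic character of $(-1)^e\det(g-1)\in k_n^\times$.

Up to normalization, the sheaf in the next lemma is the one constructed in \cite{GH}, following a letter of Deligne.
We include a proof because we need the local form (b).

\begin{lemma}\label{lem:K}
There is a Weil object $\cs{K}\in\D(V^\sharp\rtimes\Sp(V))$, isotypic for $(\Ga,\cs{L}_\psi)$, with the following properties.
\begin{itemize}
\item[(a)] $t_{\cs{K},n}=\Tr W_n$ for all $n$.
\item[(b)] After a finite extension of $k$, the group $\Sp(V)$ is covered by open sets $S$ such that $\cs{K}\cong\cs{E}_1\otimes\FT(\cs{E}_2)(e)$ on $V^\sharp\times S$. Here $\cs{E}_1,\cs{E}_2$ are rank-one local systems of weight zero, and $\FT$ is taken in the variable $v$ with respect to a nondegenerate bilinear form.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $V\ne0$.
The right side of \eqref{eq:GH} is the trace of a rank-one local system on $V^\sharp\times\Omega$.
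Let $\cs{K}$ be its intermediate extension.

The group $\Sp(V)(k_n)$ is transitive on nonzero vectors, so its elements fix one nonzero vector on average.
An element outside $\Omega$ fixes at least two, and the identity fixes more.
So $\Omega(k_n)$ contains more than half of the group, and the sets $g_0\Omega$ with $g_0\in\Omega(k_n)$ cover $\Sp(V)(k_n)$.

The operators $W_n(w,0)$, for $w\in V(k_n)$, are an orthogonal basis of the endomorphism algebra of the space of $W_n$.
Hence, for $y,y'$ in the Jacobi group,
\[
q^{ne}\Tr W_n(yy')=\sum_w\Tr W_n(y\,(-w,0))\,\Tr W_n((w,0)\,y').
\]
Take $y=(v,z)g_0$ and $y'=g$ with $g_0,g\in\Omega(k_n)$.
By \eqref{eq:GH}, $\Tr W_n((v,z)g_0g)$ equals
\[
q^{-ne}\epsilon_n(g_0)\epsilon_n(g)\,\psi_n(z+Q_{g_0}(v))\sum_w\psi_n\bigl(Q_{g_0}(w)+Q_g(w)-\omega((g_0-1)^{-1}v,w)\bigr).
\]
For fixed $g_0$, this is the trace of a complex of the form (b) on $V^\sharp\times g_0\Omega$, over $k_n$ and all its extensions.
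That complex is simple perverse by S2.
By S3 it agrees with $\cs{K}$ over $\Omega\cap g_0\Omega$, and hence over $g_0\Omega$.
This proves (a) and (b).
Isotypy, and equivariance under the connected Jacobi group, follow from (a) and S3.
\end{proof}

\subsection{Twisting by the Heisenberg--Weil sheaf}\label{ssec:theta}

Consider the following data over $k$:
\begin{itemize}
\item[\textbf{J1}] an algebraic group $JP$, where $J$ is a connected unipotent normal subgroup, $P$ is a closed subgroup, and $C=J\cap P$ is connected;
\item[\textbf{J2}] a homomorphism $f:P\to\Sp(V)$, and a $P$-equivariant surjective homomorphism $j:J\to V^\sharp$ with connected kernel, such that $C$ lies in $J_+=j^{-1}(\Ga)$.
\end{itemize}
Let $\lambda:J_+\to\Ga$ be the restriction of $j$.
We have homomorphisms
\[
\pr:J\rtimes P\to P,\qquad \pi:J\rtimes P\to JP,\qquad h=j\rtimes f:J\rtimes P\to V^\sharp\rtimes\Sp(V).
\]
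Gurevich and Hadani show that their sheaf stays simple and perverse over the subvarieties of $\Sp(V)$ that they call openly generated \cite[\S3.3]{GH}.
Here $f$ is arbitrary, and we allow coefficients.

\begin{proposition}\label{prop:theta}
The formula $\pi^*\Theta(A)=\pr^*A\otimes h^*\cs{K}$ defines an equivalence
\[
\Theta:\D(P)^{C,\lambda}\longrightarrow\D(JP)^{J_+,\lambda},
\]
which is a perverse embedding.
If $N\subset\ker f$ is connected unipotent, then $A$ is $(N,\cs{N})$-isotypic if and only if $\Theta(A)$ is.
\end{proposition}
\begin{proof}
For any $A\in\D(P)$ set $\tilde\Theta(A)=\pr^*A\otimes h^*\cs{K}$, an object of $\D(J\rtimes P)^{J_+,\lambda}$.
By S1 we may compute morphisms after keeping only the $P$-equivariance.
Then $\tilde\Theta$ has the right adjoint
\[
\Xi(B)=\pr_*R\cs{H}om(h^*\cs{K},B).
\]
Let $S$ be as in Lemma~\ref{lem:K}(b).
Over $f^{-1}(S)$, base change and the projection formula give
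\[
\tilde\Theta(A)\cong j^*\bigl(\cs{E}_1\otimes\FT(\cs{E}_2\otimes\pr^*A)(e)\bigr)
\]
on underlying complexes.
By S1 and S2, this functor is fully faithful and $t$-exact, and it preserves purity and weights.
Perversity, purity and invertibility of the unit $A\to\Xi\tilde\Theta(A)$ can be tested on underlying complexes and locally on $P$.
So $\tilde\Theta$ has the same properties.

Next let $B\in\D(J\rtimes P)^{J_+,\lambda}$, and let $B'$ be the cone of $\tilde\Theta\Xi(B)\to B$.
Then $\Xi(B')=0$, and we claim that $B'=0$.
Fix $g\in P(\bar k)$, put $\gamma=f(g)$, and let $i$ be the inclusion of the fibre $Jg$.
Base change gives
\begin{equation}\label{eq:fibre}
R\Hom(i^*h^*\cs{K},\,i^!B')=0.
\end{equation}
Both complexes descend to $V^\sharp\gamma$.
There they are invariant under conjugation by $V^\sharp$ and isotypic for $(\Ga,\cs{L}_\psi)$.
Conjugation by $u\in\ker(\gamma-1)$ moves $(v,z)\gamma$ to $(v,z+\omega(u,v))\gamma$.
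So any such complex vanishes unless $v\in\ker(\gamma-1)^\perp=(\gamma-1)V$.
If $V_1$ is a complement to $\ker(\gamma-1)$, then $V_1\times\Ga$ acts simply transitively on the affine space $((\gamma-1)V\times\Ga)\gamma$.
Thus each of our two complexes is a constant complex tensored with one and the same rank-one local system on this affine space.
The first is nonzero by Lemma~\ref{lem:K}(a), because the operators $W_n(w,0)W_n(\gamma)$ span the endomorphism algebra and so cannot all have trace zero.
Now \eqref{eq:fibre} forces $i^!B'=0$.
As $g$ was arbitrary, $B'=0$.
Hence $\tilde\Theta:\D(P)\to\D(J\rtimes P)^{J_+,\lambda}$ is an equivalence.

Right translation by $\ker f\subset P$ commutes with $\pr$ and does not change $h$.
So $\tilde\Theta$ and $\Xi$ both preserve isotypy under connected unipotent subgroups of $\ker f$.
This applies to $C$, which acts trivially on $V=J/J_+$.
The kernel of $\pi$ is $\{(c,c^{-1}):c\in C\}$.
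Therefore $\tilde\Theta(A)$ descends along $\pi$ exactly when $A\in\D(P)^{C,\lambda}$.
With S1, this gives the equivalence $\Theta$ and the last assertion.
Finally, $\Theta$ preserves simplicity because its source and target are stable under perverse subquotients.
\end{proof}

\section{Averaging over closed orbits}\label{sec:av}

For a closed $k$-subgroup $H'\subset H$, let $\Av=\Av_{H'}^H:\D(H')\to\D(H)$ be the $!$-pushforward along $[H'/H']\to[H/H]$.
Concretely, $A$ determines an $H$-equivariant complex $\tilde A$ on
\[
\tilde H=\{(gH',y)\in H/H'\times H:\ g^{-1}yg\in H'\},
\]
and $\Av(A)$ is its $!$-pushforward to $H$.

Traces need some care when $H'$ is disconnected.
A $k$-point of $[H'/H']$ is an $H'$-torsor over $k$ with an automorphism.
Call a Weil object \emph{neutral} if its Frobenius trace vanishes at all $k$-points whose torsor is nontrivial.
On a connected group every Weil object is neutral.
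A rational point $(gH',y)$ of $\tilde H$ lies over the torsor $gH'$, which is trivial exactly when $g$ can be taken in $H(k)$.
So the trace formula gives
\begin{equation}\label{eq:ind}
t_{\Av(A)}=\Ind_{H'(k)}^{H(k)}t_A\qquad\text{if $A$ is neutral.}
\end{equation}

Now let $N$ be a connected unipotent normal subgroup of $H$, let $U$ be a linear representation of $H$ of dimension $e$, and let $\nu:N\to U$ be an $H$-equivariant surjective homomorphism with connected kernel.
Put $\bar H=H/\ker\nu$, and let $a:\bar H\times U\to\bar H$ be multiplication.
For $B\in\D(\bar H)$ set
\[
\Phi(B)=\FT(a^*B)[e](e),
\]
an equivariant complex on $\bar H\times U^*$, where $\FT$ is formed with $\psi^{-1}$.
For a closed orbit $\cs{O}\subset U^*$, let $\D(H)^{\cs{O}}$ consist of the pullbacks of those $B$ for which $\Phi(B)$ is supported on $\bar H\times\cs{O}$.
This is the description of generic subcategories used in \cite{BC}.
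If $\cs{O}$ is an affine subspace $\xi+U_0^\perp$, then Fourier inversion gives
\begin{equation}\label{eq:affine}
\D(H)^{\cs{O}}=\D(H)^{\nu^{-1}(U_0),\,\xi\nu}.
\end{equation}
The next result is a form of Clifford theory for sheaves; compare \cite{BD} for unipotent groups.

\begin{proposition}\label{prop:clifford}
Suppose $\xi\in U^*(k)$ has closed orbit $\cs{O}$ and stabilizer $H'$.
Then $\Av:\D(H')^{N,\xi\nu}\to\D(H)^{\cs{O}}$ is an equivalence and a perverse embedding.
\end{proposition}
\begin{proof}
By S1 and base change we may assume $N=U$.
By S1 and S2, the functor $\Phi[-e]$ is fully faithful and $t$-exact, and it preserves and reflects simplicity.
Moreover $B$ is pure of weight $w$ if and only if $\Phi(B)$ is.

If $A$ is $(U,\xi)$-isotypic, then its transform is $A\boxtimes\delta_\xi$.
By equivariance, the transform of $\tilde A$ for translation in $y$ is $\tilde A$ placed on the graph of $(gH',y)\mapsto g\xi$.
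This transform commutes with $!$-pushforward along $H/H'$.
Hence
\[
\Phi(\Av A)\cong\iota_!\tilde A,\qquad \iota:\tilde H\to H\times U^*,\quad (gH',y)\mapsto(y,g\xi).
\]
Since $\cs{O}$ is closed, $\iota$ is a closed immersion, of codimension $e$.
So $\Av$ is a perverse embedding into $\D(H)^{\cs{O}}$.

Conversely, let $B\in\D(H)^{\cs{O}}$.
Then $\Phi(B)$ is determined by its restriction $A$ to $H\times\{\xi\}$, which is $H'$-equivariant and $(U,\xi)$-isotypic.
For $y\in H$ and $u\in U$ we have $uyu^{-1}=y\cdot(y^{-1}uy\,u^{-1})$.
So the stalk $A_y$ vanishes unless the linear form $y\xi-\xi$ is zero.
Thus $A$ is supported on $H'$ and $\Phi(B)\cong\iota_!\tilde A$.
It follows that $B\cong\Av(A)$.
\end{proof}

\section{Cuspidal characters afforded by simple perverse sheaves}\label{sec:finite}

In this section $M$ is a connected reductive group over $k$ with dual group $M^*$, and $T$ is a maximal torus.
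We write $f_\un$ for the orthogonal projection of a class function $f$ onto the span of the Deligne--Lusztig characters $R_T^M(\theta)$ \cite{DL}.
Let $\ind:\D(T)\to\D(M)$ be induction through the Grothendieck--Springer resolution, and let $\res$ be its left adjoint.
We need three known results.
\begin{itemize}
\item[\textbf{R1}] The functors $\ind$ and $\res$ are $t$-exact \cite[Theorem 5.4]{BYD}.
\item[\textbf{R2}] If $\cs{L}$ is a linear character sheaf on $T$, then $\ind\cs{L}$ is semisimple, and its endomorphism algebra is the group algebra of the stabilizer of $\cs{L}$ in the Weyl group.
It has a natural Weil structure of weight zero, with trace $R_T^M(t_{\cs{L}})$.
See \cite{L90}, and \cite[Theorem 5.5]{Sho} for small $q$.
In particular, the traces of the $\sigma$-stable simple summands of the Springer sheaf span the same space as the Green functions $Q_T^M$.
\item[\textbf{R3}] Let $\chi$ be an irreducible character in the Lusztig series of $s\in M^*(k)$. Put $L=Z_{M^*}(s)^\circ$ and $A_s=Z_{M^*}(s)(k)/L(k)$.
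There is an $A_s$-orbit of unipotent characters of $L(k)$, with sum $\Psi$, such that $\langle\chi,R_{T^*}^M(s)\rangle=\pm\langle\Psi,R_{T^*}^L(1)\rangle$ for all maximal $k$-tori $T^*\subset L$, with a sign independent of $T^*$.
If $\chi$ is cuspidal, so is $\Psi$.
See \cite[Proposition 5.1]{L88} and \cite[\S\S2.6, 3.2]{GM}.
\end{itemize}

\subsection{An obstruction}

The following applies to all simple equivariant perverse sheaves, not only to character sheaves.
It is in the spirit of the decomposition by cuspidal support in \cite{Gun}.

\begin{proposition}\label{prop:uniform}
If $A\in\D(M)$ is a simple perverse Weil sheaf with $t_A(1)\neq0$, then $t_A$ is uniform.
\end{proposition}
\begin{proof}
The stalk of $A$ at $1$ is nonzero, so $A$ has a nonzero map to a shift of the skyscraper sheaf $\delta_1$.
A shift of $\delta_1$ is a summand of the Springer sheaf $\ind\delta_1$, so $\res A\ne0$.
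By R1, $\res A$ has a simple quotient $B$, and adjunction embeds $A$ in $\ind B$.
Some power of $\sigma$ fixes $B$, so $B$ has a pure Weil structure over some $k_n$, by \cite[Corollaire VII.8]{Laf} and \cite[\S1]{Del}.
By the decomposition theorem, $A$ is a direct summand of $\ind B$.

Let $y\in M(k)$ be semisimple, let $H=Z_M(y)^\circ$, and let $\cs{U}$ be the unipotent variety of $H$.
The preimage of $y\,\cs{U}$ in the Grothendieck--Springer resolution is a disjoint union of copies of the Springer resolution of $\cs{U}$, and the map to $T$ is constant on each copy.
So $(\ind B)|_{y\,\cs{U}}$ is a direct sum of shifts of the Springer sheaf of $H$.
By R2, the function $u\mapsto t_A(yu)$ on $\cs{U}(k)$ is a linear combination of Green functions $Q_{T'}^H$.

It follows that the part of $t_A$ supported on elements with semisimple part $M(k)$-conjugate to $y$ is a linear combination of the functions $\Ind_{H(k)}^{M(k)}(yu\mapsto Q^H_{T'}(u))$.
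By the character formula \cite[Theorem 4.2]{DL}, such a function equals
\[
|T'(k)|^{-1}\sum_\theta\theta(y)^{-1}R_{T'}^M(\theta),
\]
which is uniform.
Now sum over the classes of $y$.
\end{proof}

\subsection{Uniform cuspidal characters}

We say that a reductive group has type $A$ if all its absolutely simple factors do.
Tori have type $A$.

\begin{lemma}\label{lem:typeA}
Let $L$ be a connected reductive group over $k$.
Let $\Psi$ be the sum of the orbit of a cuspidal unipotent character $\eta$ under a group of $k$-automorphisms of $L$.
If $\Psi$ is uniform, then $L$ has type $A$.
\end{lemma}
\begin{proof}
Unipotent characters do not depend on the centre.
So we may assume that $L=\prod L_j$ with each $L_j$ adjoint and $k$-simple, and write $\eta=\bigotimes\eta_j$.
Cuspidal unipotent characters of $L_j(k)$ are fixed by all $k$-automorphisms of $L_j$ \cite[\S4.5]{GM}.
Thus the spaces they span are canonically identified for isomorphic factors.
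Let $\cs{V}$ be the direct sum of these spaces over the isomorphism classes of factors, and let $\cs{V}_\un$ be the sum of their subspaces of uniform functions.
The image of $\Psi$ in the symmetric algebra of $\cs{V}$ is a positive multiple of $\prod\eta_j$, and it lies in the symmetric algebra of $\cs{V}_\un$.
Hence each linear factor $\eta_j$ is uniform.
After undoing a restriction of scalars, we may assume that $L$ is absolutely simple and $\eta$ is uniform.

We now use \cite[Chapter 4 and Theorem 4.23]{L84}.
The family of $\eta$ has an associated finite group $\Gamma$.
Let $\cs{M}$ be the set of conjugacy classes of pairs $(g,\tau)$, where $g\in\Gamma$ and $\tau$ is an irreducible character of $Z_\Gamma(g)$.
For $y=(g,\tau)$, let $f_y(a,b)$ be the conjugation-invariant function on commuting pairs in $\Gamma$ which vanishes unless $a$ is conjugate to $g$ and satisfies $f_y(g,b)=\tau(b)$.
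These functions are an orthonormal basis, and Lusztig's Fourier matrix $\{y,y'\}$ is the matrix of the exchange of $a$ and $b$.
There are $y\in\cs{M}$ and a subset $\cs{F}\subset\cs{M}$, indexing a family of characters of the Weyl group, such that
\[
\|\eta_\un\|^2=\sum_{y'\in\cs{F}}|\{y,y'\}|^2 .
\]
The lists in \cite{L84} show that $\tau'(g')=\tau'(1)$ for all $(g',\tau')\in\cs{F}$.
They also show that $\Gamma\neq1$ for every cuspidal unipotent character outside type $A$.

Write $y=(g,\tau)$.
Since $\eta$ is uniform, $(a,b)\mapsto f_y(b,a)$ is a combination of the $f_{y'}$ with $y'\in\cs{F}$.
These are invariant under $(a,b)\mapsto(a,ab)$, so $f_y(ab,a)=f_y(b,a)$.
Taking $(a,b)=(g^{-1},g)$ gives $f_y(1,g^{-1})=\tau(g^{-1})\ne0$, so $g=1$.
Taking $b=1$ then shows that the irreducible character $\tau$ of $\Gamma$ vanishes off the identity.
Hence $\Gamma=1$.
\end{proof}

\begin{theorem}\label{thm:finite}
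Let $\chi$ be an irreducible cuspidal character of $M(k)$, with $s$, $L$ and $A_s$ as in R3.
The following are equivalent.
\begin{itemize}
\item[(a)] $\chi=t_A$ for a simple perverse Weil sheaf $A\in\D(M)$.
\item[(b)] $\chi$ is uniform.
\item[(c)] $L$ has type $A$ and $A_s=1$.
\end{itemize}
In that case $A$ can be taken to be a character sheaf in the sense of Lusztig, pure of weight zero.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:uniform} shows that (a) implies (b).

Let $\cs{J}$ be the linear map with $\cs{J}(R_{T^*}^L(1))=R^M_{T^*}(s)$.
The orthogonality relations of \cite{DL} give $\langle\cs{J}f,\cs{J}f'\rangle=\sum_{a\in A_s}\langle{}^af,f'\rangle$.
So R3 gives
\begin{equation}\label{eq:jordan}
\chi_\un=\pm|A_s|^{-1}\cs{J}(\Psi_\un),\qquad \|\chi_\un\|^2=|A_s|^{-1}\|\Psi_\un\|^2 .
\end{equation}
If (b) holds, then $\Psi$ must be uniform and have $|A_s|$ constituents.
By Lemma~\ref{lem:typeA}, $L$ has type $A$.
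Such a group has at most one cuspidal unipotent character, so $A_s=1$.
This proves (c).

Assume (c).
Choose a maximal $k$-torus $T^*\subset L$, and let $(T,\cs{L})$ be dual to $(T^*,s)$.
The stabilizer $W_s$ of $\cs{L}$ contains the Weyl group $W_L$ of $L$ as a normal subgroup, with abelian quotient $\Pi=\pi_0(Z_{M^*}(s))$.
For $w\in W_s$, let $R_w$ be the Deligne--Lusztig character of the twist of $(T,\cs{L})$ by $w$.
In type $A$ every unipotent character is, up to sign, a uniform almost character \cite{L84}.
So \eqref{eq:jordan} shows that $\chi$ is uniform, and that
\[
\chi=\pm|W_L|^{-1}\sum_{w\in W_L}\Tr(w\sigma,E)\,R_w
\]
for a $\sigma$-stable irreducible representation $E$ of $W_L$, extended to $W_L\rtimes\langle\sigma\rangle$.

By R2, each $\sigma$-stable irreducible representation $E'$ of $W_s$, extended with $\sigma$ of finite order, gives a simple summand of $\ind\cs{L}$ of weight zero with trace
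\[
|W_s|^{-1}\sum_{w\in W_s}\Tr(w\sigma,E')\,R_w .
\]
Since $\Pi^\sigma=A_s=1$, the map $\sigma-1$ is bijective on $\Pi$.
Hence restriction from $W_s$-invariant functions on $W_s\sigma$ to $W_L$-invariant functions on $W_L\sigma$ is bijective and preserves averages.
In particular, the restrictions of the functions $\Tr(\,\cdot\,,E')$ form an orthonormal basis.
The constituents of $E'|_{W_L}$ form one $\Pi$-orbit, on which $\sigma$ has at most one fixed point.
So each of these restrictions is a multiple of the twisted character of a single irreducible representation of $W_L$.
One of them is therefore $c\Tr(\,\cdot\,,E)$ with $|c|=1$.
The corresponding summand has trace $\pm c\chi$, and rescaling its Weil structure proves (a) and the last assertion.
\end{proof}

\section{Application to Yu's types}\label{sec:types}

Let $F$ be a non-archimedean local field with residue field $k$.
Let $F_n$ be its unramified extension of degree $n$, and $\breve F$ the completed maximal unramified extension.
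Let $G$ be a connected reductive $F$-group, split over a finite tame Galois extension $E$, and let $x$ be a point of its enlarged building.
Put $\breve E=E\breve F$ and $I=\operatorname{Gal}(\breve E/\breve F)$, a group of order prime to $p$.
For a large integer $m$ set
\[
\bG_x=G(\breve F)_x/G(\breve F)_{x,m}.
\]
The models of \cite{Yu15} make $\bG_x$, and the subgroups of it used below, into algebraic groups over $k$.
They are quotients of Greenberg transforms, so our sheaves pull back to the setting of \cite{CR}.
By Lang's theorem, $\bG_x(k_n)=G(F_n)_x/G(F_n)_{x,m}$.
Let $\bG_{x,t}$ be the image of $G(\breve F)_{x,t}$, and put $\fg_t=\fg(\breve F)_{x,t}/\fg(\breve F)_{x,t+}$.

We use the basic properties of these filtrations from \cite[\S\S1--2]{Yu01}.
For $0<t<m$ there are equivariant Moy--Prasad isomorphisms $\bG_{x,t}/\bG_{x,t+}\cong\fg_t$, which turn commutators into brackets.
In positive depth, the groups over $\breve F$ and their graded pieces are the $I$-invariants of those over $\breve E$.

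\subsection{Quasicharacters}

Hypothesis H1 of \cite{CR} is unnecessary because the characters in a Yu datum are defined on the whole $p$-adic group.
For the normalization in (a), compare \cite[\S3.7]{Kal}.

\begin{proposition}\label{prop:chars}
Let $\phi$ be a smooth character of $G(F)$, and let $G_{\mathrm{sc}}$ be the simply connected cover of the derived group.
\begin{itemize}
\item[(a)] For some integer $a$, the character $\phi^a$ is trivial on the image of $G_{\mathrm{sc}}(F)$, and $\phi^{1-a}|_{G(F)_x}$ has order prime to $p$.
\item[(b)] Suppose $\phi$ is trivial on the image of $G_{\mathrm{sc}}(F)$. For large $m$ there is a linear character sheaf $\cs{L}$ on $\bG_x$ with $t_{\cs{L}}=\phi|_{G(F)_x}$, such that each $t_{\cs{L},n}$ extends to a character of $G(F_n)$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) The isotropic simple factors of $G_{\mathrm{sc}}(F)$ are perfect \cite{PR}.
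The anisotropic ones are norm-one groups of division algebras, whose abelianizations are finite of order prime to $p$ \cite{Rie}.
Take $a$ divisible by these orders and congruent to $1$ modulo a large power of $p$.

(b) Choose a central extension $1\to Z\to G_1\to G\to1$, split over $E$, in which $Z$ is an induced torus and $G_1$ has derived group $G_{\mathrm{sc}}$.
Let $D$ be the torus $G_1/G_{\mathrm{sc}}$.
The first Galois cohomology of $Z$ and of $G_{\mathrm{sc}}$ vanishes, so $G_1(F)$ maps onto $G(F)$ and onto $D(F)$.
Thus $\phi$ corresponds to a smooth character of $D(F)$ which is trivial on the image of $Z(F)$.
Take $m$ so large that this character is trivial on $D(F)_m$.

Put $\mathbf{Z}=Z(\breve F)/Z(\breve F)_m$ and $\mathbf{D}=D(\breve F)/D(\breve F)_m$.
Let $\bH$ be the preimage of $G(\breve F)_x$ in $G_1(\breve F)$, modulo $G_1(\breve F)_{x,m}$.
These are group schemes locally of finite type over $k$, whose identity components are quotients of parahoric subgroups.
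We have a homomorphism $\bH\to\mathbf{D}$ and a central extension
\[
1\to\mathbf{Z}\to\bH\to\bG_x\to1 .
\]
Indeed, the sequence of depth-$m$ subgroups is exact over $\breve E$, where the groups are split, and it stays exact on taking $I$-invariants.

By S4, our character is the trace of a commutative character sheaf on $\mathbf{D}$.
Let $\cs{L}_1$ be its pullback to $\bH$.
The restriction of $\cs{L}_1$ to $\mathbf{Z}$ is commutative with trace $1$, so it is trivial by S4.
A trivialization makes $\cs{L}_1$ equivariant for translation by $\mathbf{Z}$.
Since $\mathbf{Z}$ is central and the sheaf on $\mathbf{D}$ is commutative, the multiplicative structure of $\cs{L}_1$ is $\mathbf{Z}\times\mathbf{Z}$-equivariant.
So $\cs{L}_1$ descends to a linear character sheaf $\cs{L}$ on $\bG_x$.
Its trace over $k_n$ comes from a character of $D(F_n)$ that is trivial on the image of $Z(F_n)$, and hence from a character of $G(F_n)$.
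For $n=1$ this character is $\phi$.
\end{proof}

\subsection{One step of Yu's construction}\label{ssec:step}

Let $G'\subsetneq G$ be a tame twisted Levi subgroup.
Let $T\subset G'$ be a maximal torus, split over $E$, whose apartment over $E$ contains $x$.
Write $\fg=\fg'\oplus\fn$, where $\fn$ is the sum of the root spaces outside $G'$, and define $\fg'_t$ and $\fn_t$ as above.
Let $0<r<m$ and $s=r/2$.
Let $X\in\fg'^*(F)_{x,-r}$ be $G'$-invariant, and extend it by zero on $\fn$.
It induces a linear form $\bar X$ on $\fg_r$, and likewise over $\breve E$.
We assume that $X$ is generic in the sense of \cite[\S8]{Yu01}:
\begin{itemize}
\item[\textbf{GE1}] $X(H_\alpha)$ has valuation $-r$ for every root $\alpha$ outside $G'$, where $H_\alpha=d\alpha^\vee(1)$;
\item[\textbf{GE2}] the stabilizer of $\bar X$ on $\mathfrak{t}(\breve E)_r/\mathfrak{t}(\breve E)_{r+}$ in the Weyl group of $G$ is the Weyl group of $G'$.
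\end{itemize}

For $s\le t\le r$, let $\bJ_t$ be the image in $\bG_x$ of Yu's group $(G',G)(\breve F)_{x,(r,t)}$.
Over $\breve E$ that group is generated by $G'(\breve E)_{x,r}$ and the root subgroups outside $G'$ in depth $t$.
Put $\bJ=\bJ_s$ and $\bJ_+=\bJ_{s+}$.
These groups are connected unipotent and normalized by $\bG'_x$, and
\[
\bJ_r=\bG_{x,r},\quad \bJ_t/\bJ_{t+}=\fn_t\ \ (t<r),\quad \bJ\cap\bG'_x=\bG'_{x,r},\quad \bJ\bG'_x=\bG_{x,s}\bG'_x .
\]
Let $\lambda:\bJ_+\to\fg'_r\to\Ga$ be the natural projection followed by $\bar X$.
It is $\bG'_x$-invariant, and its restriction to $\bG'_{x,r}$ is surjective with connected kernel.

For $0<t\le s$, let $g\in\bG_{x,t}$ and $y\in\bJ_{r-t}$ have images $a\in\fg_t$ and $b\in\fn_{r-t}$.
Then
\begin{equation}\label{eq:comm}
\lambda([g,y])=\bar X([a,b]).
\end{equation}
This pairing vanishes for $a\in\fg'_t$, and it is perfect on $\fn_t\times\fn_{r-t}$.
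Over $\breve E$ perfectness is GE1, and it passes to $I$-invariants.
In particular, $V=\bJ/\bJ_+=\fn_s$ has a symplectic form $\omega$.
Conjugation gives a homomorphism $f:\bG'_x\to\Sp(V)$, which is trivial on $\bG'_{x,0+}$.

\begin{lemma}\label{lem:special}
There is a $\bG'_x$-equivariant $k$-homomorphism $j:\bJ\to V^\sharp$ which lifts the projection to $V$ and restricts to $\lambda$ on $\bJ_+$.
The pullback of $W_1$ along $j\rtimes f$ is the Heisenberg--Weil representation attached to $\psi\circ\lambda$ in \cite[\S11]{Yu01}.
\end{lemma}
\begin{proof}
First work over $\breve E$, where $\bJ/\ker\lambda$ becomes a central extension $\cs{H}$ of a symplectic space $V_E$ by $\Ga$.
Since $p$ is odd, Baer's formula $a\oplus b=ab[a,b]^{-1/2}$ is a commutative group law on $\cs{H}$, of $p$-power exponent.
Because $G'$ is a Levi subgroup over $E$, there is a central element $\tau\in G'(\breve E)$, of finite order prime to $p$, with $\alpha(\tau)\ne1$ for all roots $\alpha$ outside $G'$.
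It acts trivially on $\Ga$ and fixes no nonzero vector of $V_E$.
Averaging over $\langle\tau\rangle$ therefore gives a retraction $\zeta:(\cs{H},\oplus)\to\Ga$, and this is the only $\tau$-invariant retraction.
We have $\zeta(ab)=\zeta(a)+\zeta(b)+\frac12\omega(\bar a,\bar b)$, so $j(a)=(\bar a,\zeta(a))$ is a homomorphism.

By uniqueness, $\zeta$ is invariant under $G'(\breve E)_x$.
This group contains every other choice of $\tau$, so $\zeta$ does not depend on $\tau$.
Hence $\zeta$ commutes with lifts of Frobenius to $\breve E$.
Restricting $j$ to $\breve F$-points proves the first assertion.

On rational points, $j$ and $\psi$ give an equivariant special isomorphism in the sense of \cite[\S10]{Yu01}.
Yu's special isomorphism is also equivariant.
So the two differ by a $G'(F)_x$-invariant character of $V(k)$, that is, by conjugation by a $G'(F)_x$-fixed vector.
This does not change the isomorphism class of the pullback; compare \cite[\S2.3]{HM}.
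Finally, Yu regards $V(k)$ as a symplectic space over $\mathbb{F}_p$.
This makes no difference, since $\Sp(V)(k)$ is perfect when $k\ne\mathbb{F}_p$.
\end{proof}

Thus J1 and J2 hold for $\bJ$ and any closed $k$-subgroup $P$ with $\bG'_{x,r}\subset P\subset\bG'_x$.
We write $\Theta$ for the resulting functors.

\begin{lemma}\label{lem:orbit}
The $\bG_x$-orbit $\cs{O}$ of $\bar X$ in $\fg_r^*$ is closed, and the stabilizer of $\bar X$ is $\bG_{x,0+}\bG'_x$.
\end{lemma}
\begin{proof}
Put $\mathsf{G}=G(\breve E)_x/G(\breve E)_{x,0+}$, a possibly disconnected reductive group.
Define $\mathsf{G}'$ in the same way, and let $\mathsf{T}$ be the maximal torus coming from $T$.
These groups act on $\mathsf{g}=\fg(\breve E)_{x,r}/\fg(\breve E)_{x,r+}$.
The stabilizer $\mathsf{S}$ of $\bar X\in\mathsf{g}^*$ contains $\mathsf{G}'$.

Let $\alpha$ be a root of $\mathsf{G}$ outside $G'$, and let $u\ne1$ lie in its root group.
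By GE1 there is $\varpi_r\in E$ of valuation $r$, so $\mathsf{g}$ contains a nonzero vector $Y$ of weight $-\alpha$.
The toral component of $uY$ is a nonzero multiple of $\varpi_rH_\alpha$.
Hence $\bar X(uY)\ne0=\bar X(Y)$ by GE1.
The group $\mathsf{S}^\circ$ is generated by $\mathsf{T}$ and the root groups that it contains \cite[13.20]{Bor}, so $\mathsf{S}^\circ\subset\mathsf{G}'$.
Every component of $\mathsf{S}$ contains an element normalizing $\mathsf{T}$.
Such an element lifts to $N_G(T)(\breve E)_x$, and by GE2 the lift lies in $G'$.
So $\mathsf{S}=\mathsf{G}'$.

The orbit $\mathsf{G}\bar X$ is closed, because $\bar X$ is fixed by $\mathsf{T}$.
Indeed, its orbit under a Borel subgroup is an orbit of a unipotent group, hence closed, and the flag variety is proper.

Now take $I$-invariants.
We have $\mathsf{G}^I=\bG_x/\bG_{x,0+}$, similarly for $\mathsf{G}'$, and $(\mathsf{g}^*)^I=\fg_r^*$.
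This gives the stabilizer.
As in \cite{Ric}, the Lie algebra of $\mathsf{G}^I$ maps onto each tangent space of the smooth variety $(\mathsf{G}/\mathsf{G}')^I$, because taking $I$-invariants is exact.
So the $\mathsf{G}^I$-orbits on this variety are open, hence closed.
Therefore $\cs{O}$ is closed.
\end{proof}

\begin{theorem}\label{thm:step}
Define $\D(\bG_x)^{\cs{O}}$ by means of $\bG_{x,r}\to\fg_r$.
Then
\[
\Av_{\bJ\bG'_x}^{\bG_x}\circ\,\Theta:\ \D(\bG'_x)^{\bG'_{x,r},\lambda}\longrightarrow\D(\bG_x)^{\cs{O}}
\]
is an equivalence and a perverse embedding.
\end{theorem}
\begin{proof}
For $0<t\le s$ put $\bH_t=\bG_{x,t}\bG'_x$ and $\cs{C}_t=\D(\bH_t)^{\bJ_{(r-t)+},\lambda}$.
By Proposition~\ref{prop:theta}, $\Theta$ is a perverse embedding with image $\cs{C}_s$.

Let $0<t<s$.
The group $\bJ_{r-t}$ is normal in $\bH_t$.
Together, $\lambda$ and the projection give a surjection $\nu:\bJ_{r-t}\to\Ga\oplus\fn_{r-t}$ with connected kernel.
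By \eqref{eq:comm}, $\bH_t$ acts linearly on the target, an element of $\bG_{x,t}$ with image $a$ acting by
\[
(z,b)\mapsto(z+\bar X([a,b]),\,b).
\]
Let $\xi$ be the first coordinate.
Since the pairing is perfect, $\xi$ has stabilizer $\bH_{t+}$, and its orbit is the affine subspace $\xi+\fn_{r-t}^*$.
By Proposition~\ref{prop:clifford} and \eqref{eq:affine}, averaging is a perverse embedding of $\D(\bH_{t+})^{\bJ_{r-t},\lambda}$ onto $\cs{C}_t$.
The source is $\cs{C}_{t+\varepsilon}$ for small $\varepsilon>0$.

The filtrations have finitely many jumps.
So after finitely many steps we reach $\D(\bH_{0+})^{\bG_{x,r},\lambda}$.
By Lemma~\ref{lem:orbit}, Proposition~\ref{prop:clifford} applies once more, now to $\bG_{x,r}\to\fg_r$ and $\xi=\bar X$.
Transitivity of averaging completes the proof.
\end{proof}

\subsection{Review of Yu's types}\label{ssec:yu}

We use the following parts of a Yu datum \cite[\S\S3, 15]{Yu01}; see also \cite{Fin}.
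\begin{itemize}
\item[\textbf{Y0}] A tame twisted Levi sequence $G^0\subsetneq\dots\subsetneq G^d=G$ with $Z(G^0)/Z(G)$ anisotropic, and a point $x$ in the building of $G^0$.
\item[\textbf{Y1}] An irreducible representation $\varrho$ of $M(k)$, where $M=\bG^0_x/\bG^0_{x,0+}$, whose restriction to $M^\circ(k)$ is cuspidal.
\item[\textbf{Y2}] Smooth characters $\phi_i$ of $G^i(F)$ for $0\le i\le d$. For $i<d$ the character $\phi_i$ is generic of depth $r_i$, and $0<r_0<\dots<r_{d-1}$.
\end{itemize}
Genericity means that $\phi_i=\psi\circ\lambda_i$ on $G^i(F)_{x,r_i}$, where $\lambda_i$ comes from a generic element for $G^i\subset G^{i+1}$ as in Section~\ref{ssec:step}.
Let $\bJ^{i+1}$, $\bJ^{i+1}_+$ and $\Theta_i$ be the other objects attached to this step.
Put $\bJ^0_+=\bG^0_{x,0+}$ and $\lambda_{-1}=0$.
Define
\[
\bK^0=\bG^0_x,\qquad \bK^{i+1}=\bJ^{i+1}\bK^i .
\]
Then $\bK^i$ is an extension of $M$ by a connected unipotent group, and $\bK^i(k)=\oK^i/G^i(F)_{x,m}$ by Lang's theorem.

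The first type is $\orho_0=\varrho\otimes\phi_0$.
Given $\orho_i$, the representation $\pr^*\orho_i\otimes h^*W_1$ of $\bJ^{i+1}(k)\rtimes\bK^i(k)$ descends to $\bK^{i+1}(k)$, and its twist by $\phi_{i+1}$ is $\orho_{i+1}$.
Thus $\orho_i=\varrho\otimes\kappa_i$, where $\kappa_i$ is the result of the same recursion started from the trivial representation of $M(k)$.
By induction, $\kappa_i$ is irreducible on the kernel of $\bK^i(k)\to M(k)$.

Choose integers $a_i$ for the $\phi_i$ by Proposition~\ref{prop:chars}(a).
The character $\phi_i^{1-a_i}$ of $\oK^i$ has order prime to $p$, so it is inflated from $M(k)$.
Replacing each $\phi_i$ by $\phi_i^{a_i}$ changes no $\lambda_i$.
From now on $\kappa_i$ is formed with the characters $\phi_j^{a_j}$, so that the original types are
\begin{equation}\label{eq:type}
\orho_i=\varrho_i\otimes\kappa_i,\qquad \varrho_i=\varrho\otimes\prod_{j\le i}\phi_j^{1-a_j}.
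\end{equation}
A character of order prime to $p$ is trivial on unipotent elements, so multiplication by it permutes the Deligne--Lusztig characters.
Hence, for connected $M$, $\varrho_i$ is uniform if and only if $\varrho$ is.

Let $\cs{L}_i$ be the sheaf on $\bG^i_x$ attached to $\phi_i^{a_i}$ by Proposition~\ref{prop:chars}(b).
Lemma~\ref{lem:inj} gives
\begin{equation}\label{eq:restr}
\cs{L}_i\cong\lambda_i^*\cs{L}_\psi\quad\text{on }\bG^i_{x,r_i}\qquad(i<d).
\end{equation}
So the characters $t_{\cs{L}_i,n}$ with $i<d$ are generic over $F_n$.
Let $\kappa_{i,n}$ be the representation of $\bK^i(k_n)$ which Yu's recursion over $F_n$ builds from the characters $t_{\cs{L}_j,n}$.
Then $\kappa_{i,1}=\kappa_i$.

\subsection{Geometrization of all types}

Define functors $\Y_i:\D(M)\to\D(\bK^i)$ by
\[
\Y_0(A)=\cs{L}_0\otimes\inf(A),\qquad \Y_{i+1}(A)=\cs{L}_{i+1}\otimes\Theta_i(\Y_i(A)),
\]
where $\inf$ denotes pullback from $M$.
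The proof below shows that $\Y_i(A)$ lies in the domain of $\Theta_i$.

\begin{definition}\label{def:isotypic}
An object of $\D(\bK^i)$ is \emph{isotypic} if, for $0\le j\le i$, it is isotypic under $\bJ^j_+$ for the sheaf $\lambda_{j-1}^*\cs{L}_\psi\otimes\cs{L}_j\otimes\dots\otimes\cs{L}_i$.
\end{definition}

The groups $\bJ^j_+(k_n)$ generate Yu's group $K^i_+$ over $F_n$, and they act in $\kappa_{i,n}$ through the traces of these sheaves.
By S3, a simple perverse Weil sheaf on the variety $\bK^i$ is isotypic as soon as its trace functions over all $k_n$ transform in that way.

\begin{theorem}\label{thm:main}
For every Yu datum and every $0\le i\le d$, the following hold, with $\Av$ denoting averaging from $\bK^i$ to $\bG^i_x$.
\begin{itemize}
\item[(a)] The functor $\Y_i$ is a perverse embedding, and its essential image consists of the isotypic objects.
\item[(b)] For every Weil object $A\in\D(M)$ and every $n$,
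\[
t_{\Y_i(A),n}=\inf(t_{A,n})\cdot\Tr(\kappa_{i,n}).
\]
\item[(c)] The functor $\Av\circ\Y_i:\D(M)\to\D(\bG^i_x)$ is a perverse embedding. If $A$ is neutral, then the trace of $\Av\Y_i(A)$ is induced from $t_{\Y_i(A)}$.
\item[(d)] There is an isotypic semisimple perverse Weil sheaf $\cs{F}_i\in\D(\bK^i)$ such that
\[
t_{\cs{F}_i}=\Tr(\orho_i)\qquad\text{and}\qquad t_{\Av(\cs{F}_i)}=\Tr\bigl(\Ind_{\oK^i}^{G^i(F)_x}\orho_i\bigr).
\]
It is the image under $\Y_i$ of a sum of Lusztig's admissible complexes on $M$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) For $i=0$ this is S1.
Suppose it holds for some $i<d$.
The group $\bG^i_{x,r_i}$ lies in $\bJ^i_+$, and $\lambda_{i-1}$ vanishes on it.
By \eqref{eq:restr}, isotypic objects of $\D(\bK^i)$ therefore lie in the domain of $\Theta_i$.
The groups $\bJ^j_+$ with $j\le i$ lie in $\bG^i_{x,0+}$, and so in the kernel of $f$.
By Proposition~\ref{prop:theta}, an object $B\in\D(\bK^{i+1})$ is thus isotypic if and only if $\cs{L}_{i+1}^{-1}\otimes B\cong\Theta_i(B')$ with $B'$ isotypic.
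The same proposition shows that $\Y_{i+1}$ is a perverse embedding.

(b) By Lemmas~\ref{lem:K}(a) and \ref{lem:special}, the recursion defining $\Y_i$ becomes Yu's recursion on trace functions.

(c) Write $J=\bJ^{i+1}$, $P=\bK^i$ and $P'=\bG^i_x$.
Inside $J\rtimes P'$, the subgroup $J\rtimes P$ is the preimage of $P$ under $\pr$, and also of $JP$ under $\pi$.
So base change and the projection formula give $\Av_{JP}^{JP'}\circ\,\Theta_i\cong\Theta_i\circ\Av_P^{P'}$.
Here $\Av_P^{P'}$ preserves $(\bG^i_{x,r_i},\lambda_i)$-isotypy, because this pair is invariant under $P'$.
Hence
\[
\Av\Y_{i+1}(A)\cong\cs{L}_{i+1}\otimes\Av_{JP'}^{\bG_x^{i+1}}\Theta_i\bigl(\Av\Y_i(A)\bigr),
\]
and the first assertion follows from Theorem~\ref{thm:step} by induction.

The maps $\pr$, $\pi$ and $\bK^0\to M$ are surjective with connected kernels.
So they induce bijections on classes of torsors over $k$, and surjections on $k$-points of the conjugation quotient stacks.
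Therefore $\Y_i$ preserves neutrality, and \eqref{eq:ind} gives the second assertion.

(d) By \cite[Theorem 21.21]{L04}, the traces of the $\sigma$-stable admissible complexes on $M$ form a basis of the $M^\circ(k)$-invariant functions on $M(k)$.
These complexes are simple $M^\circ$-equivariant perverse sheaves, and there is no condition on $\pi_0(M)$.
Absorbing the nonzero coefficients into the Weil structures, we obtain a direct sum $A'$ of them with
\[
t_{A'}=|\pi_0(M)(k)|^{-1}\Tr(\varrho_i).
\]
Let $A$ be the pushforward of $A'$ along the finite \'etale map $[M/M^\circ]\to[M/M]$.
It is semisimple perverse, and its underlying complex is the sum of the $\pi_0(M)$-conjugates of $A'$.
It is neutral, since $M^\circ$-torsors over $k$ are trivial.
Its trace is the sum of the $\pi_0(M)(k)$-conjugates of $t_{A'}$, which is $\Tr(\varrho_i)$.
Take $\cs{F}_i=\Y_i(A)$, and apply (a), (b), (c) and \eqref{eq:type}.
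\end{proof}

\begin{theorem}\label{thm:simple}
Suppose $M$ is connected and $\varrho$ lies in the Lusztig series of $s\in M^*(k)$.
For each $i$, the following are equivalent.
\begin{itemize}
\item[(a)] $\Tr(\orho_i)$ is the trace of a simple isotypic perverse Weil sheaf $\cs{F}_i\in\D(\bK^i)$.
\item[(b)] $\varrho$ is uniform.
\item[(c)] $Z_{M^*}(s)^\circ$ has type $A$ and contains $Z_{M^*}(s)(k)$.
\end{itemize}
In that case $\cs{F}_i$ can be taken pure of weight zero.
Then $\Av(\cs{F}_i)$ is a simple perverse sheaf on $\bG^i_x$, pure of weight zero, whose trace is the character of $\Ind_{\oK^i}^{G^i(F)_x}\orho_i$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main}(a), the simple isotypic perverse Weil sheaves are the objects $\Y_i(A)$ with $A$ a simple perverse Weil sheaf on $M$.
Since $\kappa_i$ is irreducible on the kernel of $\bK^i(k)\to M(k)$, its character does not vanish identically on any fibre of this map.
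So, by Theorem~\ref{thm:main}(b) and \eqref{eq:type}, we have $t_{\Y_i(A)}=\Tr(\orho_i)$ if and only if $t_A=\Tr(\varrho_i)$.
The equivalences now follow from Theorem~\ref{thm:finite}, applied to $\varrho_i$ and to $\varrho$.
The remaining assertions follow from that theorem and Theorem~\ref{thm:main}(a), (c).
\end{proof}

\begin{corollary}
The character of $\orho_i$ is the trace of a simple equivariant perverse sheaf, pure of weight zero, in each of the following cases:
\begin{itemize}
\item[(a)] $G$ is an inner form of $\GL_n$;
\item[(b)] $M$ is connected and $\Tr(\varrho)=\pm R_T^M(\theta)$.
\end{itemize}
If $G^0$ is a torus, then $\Tr(\orho_i)$ is the trace of a pure equivariant perverse sheaf whose restriction to each connected component of $\bK^i$ is simple.
\end{corollary}
\begin{proof}
In case (a), $M$ is a restriction of scalars of a general linear group, so semisimple centralizers in $M^*$ are connected of type $A$.
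Case (b) is immediate.
If $G^0$ is a torus, then $M$ is commutative and $\varrho_i$ is a character.
Apply $\Y_i$ to the commutative character sheaf given by S4.
\end{proof}

We end with a type for which no simple sheaf exists, even outside the isotypic category.

\begin{example}\label{ex:SL2}
Let $G=\SL_2$, let $x$ be the standard vertex, and take $d=0$ and $\phi_0=1$.
Let $\varrho$ be one of the two cuspidal representations of $\SL_2(k)$ of dimension $(q-1)/2$.
Suppose that, at some level $m$, a simple perverse Weil sheaf $\cs{F}\in\D(\bG_x)$ has trace $\Tr(\orho_0)$.
Through the equivariant structure, the central element $-1$ acts on $\cs{F}$ by a scalar.
This scalar is $1$, because the connected group $\bG_x$ acts trivially on the cohomology of the nonzero stalk at the identity.
So $\cs{F}$ is equivariant under $\bG_x/\{\pm1\}$, which is the corresponding group for $\PGL_2$.
Then $\Tr(\varrho)$ is invariant under conjugation by $\PGL_2(k)$.
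This is false, since that group exchanges the two representations.
\end{example}

\end{document}
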